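\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}
\newtheorem{example}[theorem]{\sc Example}

\newcommand{\bF}{{\mathbb F}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\e}{\varepsilon}
\newcommand{\ev}{{\rm ev}}
\newcommand{\odd}{{\rm odd}}
\newcommand{\fj}{{\mathfrak j}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fr}{{\mathfrak r}}

\begin{document}

\title[Symmetry and maps onto simply connected manifolds]{Periodic maps, circle actions and degree one maps onto simply connected manifolds}
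\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every odd prime $p$ and in every large dimension, we construct a closed simply connected manifold $M$ with the following property. If a closed manifold maps onto $M$ with degree prime to $p$, then it has no diffeomorphism of order $p$ homotopic to the identity, and hence no non-trivial smooth circle action. Results of this kind were known for aspherical targets. It follows that a long random connected sum of simply connected manifolds of large dimension has no circle action. The obstruction is a secondary class in Morava $K$-theory.
\end{abstract}

\maketitle

\section{Introduction and results}\label{intro}

One says that a manifold $N$ \textit{dominates} a manifold $M$ of the same dimension if there is a map $N\to M$ of degree one. For instance, a connected sum dominates each of its summands. Here and below, manifolds are smooth, closed, connected and oriented, and group actions are smooth.

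Complicated manifolds are expected to have few symmetries. Raymond and Schultz asked for a precise form of the statement that a manifold chosen at random has very little symmetry, and they singled out the simply connected case, see \cite{BH1, Pu2}. We measure how complicated a manifold is by what it dominates. From this point of view, what is known depends sharply on the fundamental group.

\smallskip
\noindent
\textbf{Fact 1.} Let $M$ be aspherical, with centreless fundamental group. By a theorem of Borel \cite{CR}, no non-trivial periodic map of $M$ is homotopic to the identity. The same holds for every manifold which dominates $M$, by the work of Schoen and Yau \cite{SY} and of Donnelly and Schultz \cite{DS}. Further obstructions to circle actions which pass from $M$ to the manifolds dominating it are due to Browder and Hsiang \cite{BH2}, Gromov \cite{Gr} and Yano \cite{Ya}. All of them come from the fundamental group.

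\noindent
\textbf{Fact 2.} There are simply connected manifolds without circle actions. Spin manifolds with non-zero $\hat A$-genus are examples \cite{AH}. Puppe \cite{Pu1, Pu2} found obstructions in the cohomology ring and showed that they apply to most members of a natural family of $6$-manifolds; see also \cite{Kr}. These arguments use the whole tangent bundle or the whole cohomology ring, and give no information on a dominating manifold.

\smallskip
This leads to two questions, of which the second is the problem of Raymond and Schultz for connected groups.

\smallskip
\noindent
(A). \textit{Can the lack of symmetry of a simply connected manifold be inherited by all the manifolds which dominate it?}

\noindent
(B). \textit{Is the absence of circle actions typical among the simply connected manifolds of a given large dimension?}

\smallskip
To our knowledge, no example as in (A) was known. We prove:

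\begin{theorem}\label{t:main}
Let $p$ be an odd prime. For every large enough $m$ there is a simply connected $m$-manifold $M$ with the following property. Let $N$ be an $m$-manifold, $f:N\to M$ a map, and $g$ a diffeomorphism of $N$ of order $p$ such that $f\circ g$ is homotopic to $f$. Then $p$ divides $\deg f$.
\end{theorem}

No assumption is made on the fundamental group of $N$ or on the fixed points of $g$. The theorem answers (A), and it answers (B) in the following precise form.

\begin{corollary}\label{c:main}
Let $m$ and $M$ be as in Theorem \ref{t:main}.
\begin{enumerate}
\item No manifold which dominates $M$ admits a non-trivial action of a compact connected Lie group. This applies to $M\# N$ for every $N$.
\item Let $N_1,N_2,\ldots$ be chosen independently, according to a probability measure which gives positive mass to each diffeomorphism class of simply connected $m$-manifolds. Then, almost surely, $N_1\#\cdots\#N_k$ has no non-trivial circle action for all large $k$.
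\end{enumerate}
\end{corollary}

Indeed, an action as in (1) yields an effective circle action, which contains an element of order $p$ isotopic to the identity. In (2), almost surely one of the $N_i$ is diffeomorphic to $M$.

\begin{example}
A $K3$ surface has no circle action, by \cite{AH}. It is dominated by $K3\#\bC P^2$, which is a connected sum of projective planes with both orientations \cite{Mo} and therefore has one. So the $\hat A$-genus does not answer (A). On the other hand, Theorem \ref{t:main} remains true when $M$ is replaced by $M\#(-M)$, all of whose characteristic numbers, except possibly the Euler characteristic, vanish.

The hypothesis $f\circ g\simeq f$ cannot be dropped. Attach $p$ copies of $M$ to $S^m$ along a free orbit of a rotation of order $p$. The result dominates $M$ and has a diffeomorphism of order $p$.
\end{example}

The proof imitates a fundamental group inside a simply connected manifold. We take a finite $p$-group and retain only the products of two or more of its one-dimensional cohomology classes. In Morava $K$-theory such products behave like Pl\"ucker coordinates, so that the missing classes can be recovered after multiplication by a determinant (Section \ref{prep}). This gives classes which descend to the orbit space of $g$ (Section \ref{criterion}). In Section \ref{proof} we find a manifold on which one of them is non-zero. The last section treats homologically trivial actions and states what remains open.

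The main outside ingredient is the computation by Ravenel and Wilson \cite{RW} of the Morava $K$-theory of Eilenberg--Mac Lane spaces. Our finite group is an odd order relative of the Suzuki $2$-groups of \cite{Hi}. The idea of using cohomology classes of a $p$-group which cannot be seen on commuting elements is that of Bogomolov \cite{Bo}; it was applied to extension problems for group actions by Samperton \cite{Sa}. Classes of odd degree in the Morava $K$-theory of finite groups were first found by Kriz \cite{Kz}.

\section{Preparations}\label{prep}

We fix the odd prime $p$ and write $H^*$ for cohomology with coefficients in $\bF_p$. Spaces have the homotopy type of CW complexes. The constructions depend on an even integer $\nu\ge 30$ and on integers $r,h>\nu$, which will be chosen in Section \ref{proof}. It is essential that the constants $c_0$, $c$, $q$ below depend only on $p$.

\subsection{Markings.}\label{ss:mark}
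Let $\bF$ be the field with $p^\nu$ elements, $V$ its additive group and $V^*=\operatorname{Hom}(V,\bF_p)$. For an $\bF_p$-vector space $U$, we denote by $\varphi$ the map $u\otimes t\mapsto u\otimes t^p$ of $U\otimes \bF$. The functions $\e_\sigma(t)=t^{p^\sigma}$, for $\sigma\in\bZ/\nu$, form a basis of $V^*\otimes\bF$, and $\varphi\e_\sigma=\e_{\sigma+1}$. The span of the products
\begin{equation}\label{eq:W}
\e_\sigma\e_{\sigma+\nu/2},\qquad \e_\sigma\e_{\sigma+\nu/2+1}\qquad(\sigma\in\bZ/\nu)
\end{equation}
is stable under $\varphi$. It is therefore equal to $W^*\otimes\bF$ for a subspace $W^*\subset\bigwedge^2V^*$.

Let $\Lambda$ be the subalgebra of the exterior algebra on $(V^r)^*$ obtained by omitting degree one. We write $\e^i_\sigma$ for the basis vectors coming from the $i$-th copy of $V$.

\begin{definition}
A \textit{marking} of a space $X$ is a homomorphism of graded algebras $\Lambda\to H^*(X)$ which vanishes on the $r$ copies of $W^*$.
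\end{definition}

Let $\cF$ be the free graded commutative algebra on $\Lambda^2\oplus\Lambda^3$. It maps onto the quotient of $\Lambda$ by the ideal generated by the copies of $W^*$, and the kernel $\fr$ is finitely generated. Let $\cE$ be the product of spaces $K(\bZ/p,2)$ and $K(\bZ/p,3)$, one for each element of a basis of $\Lambda^2$ and of $\Lambda^3$. Then $\cF$ maps to $H^*(\cE)$, and the markings of $X$ are the homotopy classes of maps $X\to\cE$ which kill $\fr$.

\subsection{Coordinates in Morava $K$-theory.}\label{ss:morava}
We write $K^*(X)=K(h)^*(X)\otimes\bF$, so that $K^*=\bF[v^{\pm1}]$ with $v$ of degree $2-2p^h$. The even part $K^\ev(X)$ is a commutative $\bF$-algebra. We use two standard facts. For a cyclic $p$-group $A$ one has $K^*(BA)=K^*[y]/(y^{|A|^h})$, where $y$ is the Euler class of a faithful character \cite{RW}. Secondly, the connective cover of $K(h)$ gives natural isomorphisms
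\begin{equation}\label{eq:low}
K^i(X)\simeq H^i(X)\otimes\bF\qquad\text{if }\ \dim X<2p^h-2\ \text{ and }\ 0\le i<2p^h-2,
\end{equation}
which respect products and Euler classes in this range.

Let $\theta_0,\ldots,\theta_{h-1}$ be exterior variables, and let $\theta_I$ be their ordered product over a set $I$ of indices. The variable $\theta_0$ will only be needed in \S \ref{ss:pl}.

\begin{lemma}\label{l:coord}
There is a natural ring homomorphism
\[
\Phi:H^*(X)\otimes\bF\to K^\ev(X)\otimes{\textstyle\bigwedge}(\theta_1,\ldots,\theta_{h-1}),\qquad
\Phi(x)=\sum_{|I|=\deg x}\xi_I(x)\,\theta_I,
\]
where $\xi_I(x)$ has degree $2\sum_{j\in I}p^j$, with the following properties.
\begin{enumerate}
\item If $e\in H^1(X)$ and $y$ is the Euler class of the associated line bundle, then $\xi_j(e)=y^{p^j}$.
\item If $h-1\notin I$, then $\xi_I(x)^p=\xi_{I+1}(\varphi x)$. If $h-1\in I$, then $\xi_I(x)^p=0$.
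\item If $w\in H^2(X)$ is the reduction of an integral class, then $\Phi(w)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $E_d=K(\bZ/p,d)$. Let $a_j\in K(h)_*(E_1)$ be dual to $y^{p^j}$, with respect to the basis of powers of $y$. Let $\circ$ be the product induced by the cup products $E_d\times E_{d'}\to E_{d+d'}$. By \cite[Theorem 9.2]{RW}, for $1\le d<h$ the Hopf algebra $K(h)_*(E_d)$ is finite dimensional and concentrated in even degrees. The products $a_I=a_{j_1}\circ\cdots\circ a_{j_d}$, for $1\le j_1<\cdots<j_d\le h-1$, form a basis of its indecomposables. Moreover, the $a_j$ anticommute for $\circ$.

Let $\xi_I$ be the dual basis of the primitive elements of $K(h)^*(E_d)$. These are additive operations, which we extend $\bF$-linearly. The pull-back of $\xi_I$ by the cup product is primitive in each variable, so it is determined by its values on the elements $a_{I'}\otimes a_{I''}$. This shows that $\Phi$ is multiplicative in degrees less than $h$. In higher degrees the target is zero.

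The formal group law is additive modulo terms of degree $\ge p^h$. Hence $y^{p^j}$ is primitive for $j\ge1$, which gives (1). The pull-back by $E_1^d\to E_d$ therefore sends $\xi_I$ to $\det(y_t^{p^j})_{1\le t\le d,\,j\in I}$, and is injective on primitive elements. Since $\xi_I^p$ is primitive and $y^{p^h}=0$, we get (2). It is enough to prove (3) for $\bC P^\infty$. Its self-map which multiplies $H^2(\bC P^\infty;\bZ)$ by $p$ kills $w$ and is injective on $K^*$.
\end{proof}

\subsection{A functional $p$-th power.}\label{ss:func}
The following is a variant of Steenrod's functional cup product. Let $u:X\to T$ be a map, viewed as an inclusion, and assume that $K^\odd(T)=0$. Let $s\in K^\ev(T)$ satisfy $u^*s=0$ and $s^p=0$. Lift $s$ to $\bar s\in K^\ev(T,X)$. By the exact sequence of the pair, there is a unique class
\[
\langle s\rangle\in K^\odd(X)\qquad\text{such that}\qquad\delta\langle s\rangle=\bar s^{\,p}.
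\]
It does not depend on the lift, since a relative class with zero image in $K^*(T)$ annihilates all relative classes. In particular, $\langle s\rangle$ is natural for homotopy commutative squares.

\begin{lemma}\label{l:func}
\
\begin{enumerate}
\item The class $\langle s\rangle$ is additive in $s$, and $\langle ts\rangle=(u^*t)^p\langle s\rangle$ for $t\in K^\ev(T)$.
\item If $t,t'\in K^\ev(T)$ satisfy $t^p=0$ and $u^*t'=0$, then $\langle tt'\rangle=0$.
\item If $x\in H^*(T)$ vanishes on $X$ and $h-1\in I$, then $\langle\xi_I(x)\rangle=0$.
\item There is a non-zero scalar $\gamma$ such that, if $\dim X<2p^{h-1}$, then
$v\langle\xi_{h-1}(\e)\rangle=\gamma\,u^*(\varphi\e)$ for all $\e\in H^1(T)\otimes\bF$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) holds because $K^\ev(T,X)$ is commutative of characteristic $p$. For (2), use the lift $t\,\bar{t'}$. In (3), the composite $X\to T\to E_d$ is null-homotopic, so the class is pulled back from $K^\odd(\mathrm{point})=0$.

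By (1) and naturality, (4) reduces to the case where $T=B\bZ/p$, $X$ is the lens space of dimension $2p^{h-1}-1$, and $s=y^{p^{h-1}}$. Then $v\langle s\rangle$ lies in $K^1(X)=H^1(X)\otimes\bF$. To see that it is not zero we restrict to $S^1\subset X$. This circle is, up to homotopy, the sphere bundle of the line bundle over $T$. So $K^*(T,S^1)$ is free over $K^*(T)$ on a Thom class $U$, with $U^2=yU$. The lift $y^{p^{h-1}-1}U$ of $s$ has $p$-th power $y^{p^h-1}U\neq0$.
\end{proof}

\subsection{Recovering the classes of degree one.}\label{ss:pl}

\begin{lemma}\label{l:pl}
Let $E$ be an $\bF_p$-vector space containing independent vectors $\e_1,\ldots,\e_{12}$. Let $\Theta$ be a free module of finite rank over a commutative $\bF_p$-algebra $R$. Let $\Psi:\bigwedge^{\ge2}E\to\bigwedge\Theta$ be a multiplicative linear map of degree zero such that some coefficient of $\Psi(\e_1\cdots\e_{12})$ is a unit. Then $\Psi$ is induced by a unique linear map $\lambda:E\to\Theta$.
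\end{lemma}

\begin{proof}
For $1\le i\le6$ and $\e\in E$, put $\alpha_i=\Psi(\e_{2i-1}\e_{2i})$ and $A_i=\Psi(\e_{2i-1}\e_{2i}\e)$. We show that the equations $\alpha_i\lambda(\e)=A_i$ have a unique solution and that this solution induces $\Psi$. For this we may assume that $R$ is local.

Each $\alpha_i$ has a unit coefficient. So $\alpha_i=a_ib_i+\alpha_i'$, where $a_i,b_i$ belong to a basis and $\alpha_i'$ involves only the other basis vectors. From $\alpha_i^2=0$ and $p\ne 2$ we get $\alpha_i'=0$. Since $\alpha_1\cdots\alpha_6$ has a unit coefficient, the twelve vectors $a_i,b_i$ belong to one basis of $\Theta$, which we now use. Uniqueness follows.

We have $A_i\alpha_j=A_j\alpha_i$. A monomial of $A_i$ has degree three, so it avoids $a_j$ and $b_j$ for some $j\ne i$. It is therefore divisible by $\alpha_i$. Thus $A_i=\alpha_i\lambda_i$, and $\alpha_i\alpha_j(\lambda_i-\lambda_j)=0$. Hence a given basis vector has the same coefficient in all the $\lambda_i$ for which it differs from $a_i$ and $b_i$. These coefficients define the solution $\lambda(\e)$.

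Let $d\in\{2,3\}$ and $\eta_1,\ldots,\eta_d\in E$. Then $\Psi(\eta_1\cdots\eta_d)-\lambda(\eta_1)\cdots\lambda(\eta_d)$ is killed by the product of any $d$ of the $\alpha_i$. It is zero, since a monomial of degree $d$ avoids at least $d$ of the six pairs. Finally, $\bigwedge^{\ge2}E$ is generated in degrees two and three.
\end{proof}

We need a version of this lemma in which the relevant coefficient may be nilpotent. Let $R$ be a commutative $\bF$-algebra. By a \textit{point over $R$} we mean a homomorphism of graded algebras
\[
\Psi:\Lambda\otimes\bF\to R\otimes{\textstyle\bigwedge}(\theta_0,\ldots,\theta_{h-1})
\]
which vanishes on the copies of $W^*$. Its \textit{coordinates} $X_{\mu,I}$ are the coefficients of $\theta_I$ in $\Psi(\mu)$, where $\mu$ is a product of two or three basis vectors. Put $0^+=0$, and $j^+=j+1$ for $j>0$. We call $\Psi$ a \textit{Frobenius point} if
\begin{equation}\label{eq:frob}
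X_{\mu,I}^{\,p}=X_{\varphi\mu,I^+}\qquad\text{whenever }h-1\notin I.
\end{equation}
Let $Y_i$ be the coefficient of $\theta_1\cdots\theta_{12}$ in $\Psi(\e^i_1\e^i_2)\cdots\Psi(\e^i_{11}\e^i_{12})$, viewed as a polynomial in the coordinates, and let
\[
\Pi=Y_1\cdots Y_r.
\]
Polynomials in the coordinates are graded by the number of occurrences of each index $j$.

\begin{lemma}\label{l:ell}
There are integers $c_0$ and $c$, depending only on $p$, and homogeneous polynomials $\ell^i_j(\e)$ in the coordinates, for $1\le i\le r$, $0\le j<h$ and every basis vector $\e$, with the following properties. The polynomial $\ell^i_j(\e)$ involves only the indices $1,\ldots,12,j$. It has degree one in $j$ if $j\notin\{1,\ldots,12\}$. On the minors of a matrix $(\lambda_j(\e))$ it takes the value $Y_i^{c_0}\lambda_j(\e)$. At every point over $R$ and for every $P\in R$:
\begin{enumerate}
\item if $P\,\ell^i_j(\e)=0$, then $P\,(Y_iY_{i'})^c\,\ell^{i'}_j(\e)=0$;
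\item if $P\,\ell^1_0(\e)=0$ for all $\e$, then $P\,Y_1^c\,X_{\mu,I}=0$ whenever $0\in I$;
\item $Y_i^c\,\ell^i_j(\e^i_{\nu/2+2})=0$;
\item if the point is a Frobenius point, $j<h-1$ and $P\,\ell^i_j(\e)=0$, then $P\,Y_i^c\,\ell^i_{j^+}(\varphi\e)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S$ be a set of basis vectors and $J$ a set of indices. Let $U(S,J)$ be the $\bF_p$-algebra, generated by the corresponding coordinates, which represents the multiplicative maps $\bigwedge^{\ge2}\langle S\rangle\to\bigwedge(\theta_j: j\in J)$ of degree zero. A point over $R$ gives a homomorphism $U(S,J)\to R$, by restricting to $S$ and setting the other $\theta_j$ equal to zero.

Suppose that $S$ contains $\e^i_1,\ldots,\e^i_{12}$ and that $J$ contains $1,\ldots,12$. Lemma \ref{l:pl} gives elements $\lambda_j(\e)\in U(S,J)[1/Y_i]$ whose minors are the coordinates. By uniqueness, they are homogeneous and are compatible with enlarging $S$ and $J$. For the smallest such $S$ and $J$ containing $\e$ and $j$, we write $\lambda_j(\e)=\ell^i_j(\e)/Y_i^{c_0}$. The assertion on the minors of a matrix follows, as it can be checked for the generic matrix after inverting $Y_i$.

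Consider now the following identities.

(1) After inverting $Y_iY_{i'}$, uniqueness gives $Y_i^{c_0}\ell^{i'}_j(\e)=Y_{i'}^{c_0}\ell^i_j(\e)$.

(2) After inverting $Y_1$, the element $Y_1^{|I|c_0}X_{\mu,I}$ is a minor of the matrix $(\ell^1_j(\e))$.

(3) Put $\e=\e^i_{\nu/2+2}$. Impose $\Psi(\e^i_1\e)=\Psi(\e^i_2\e)=0$, which holds at every point by \eqref{eq:W}, and invert $Y_i$. Since $\lambda(\e^i_1)$ and $\lambda(\e^i_2)$ belong to a basis, we get $\lambda(\e)=0$.

(4) Let $S,J$ be the smallest sets for $\e,j$. In $U(S\cup\varphi S,J\cup J^+)$, impose \eqref{eq:frob} for the coordinates of $U(S,J)$, and invert $Y_i$. The elements $X_{\mu,I}^p$ are the minors of both matrices $(\lambda_{t}(\eta)^p)$ and $(\lambda_{t^+}(\varphi\eta))$, where $\eta\in S$ and $t\in J$. By uniqueness these matrices are equal. Hence $\ell^i_j(\e)^p=Y_i^{(p-1)c_0}\ell^i_{j^+}(\varphi\e)$.

Each identity holds without localisation once it is multiplied by a power of the inverted element, and it then implies the corresponding assertion. The sets of vectors and of indices which occur have at most $30$ elements. Up to relabelling, we have thus used only finitely many rings and identities, from a list which does not depend on $\nu$, $r$, $h$. So $c_0$ and $c$ can be chosen uniformly.
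\end{proof}

The next lemma is the reason for taking many copies of $V$. The argument has up to $\nu$ steps, but each step uses a new factor of $\Pi$.

\begin{lemma}\label{l:chain}
At a Frobenius point, $\Pi^{6c}\,\ell^1_j(\e)=0$ for $j\in\{0,h-1\}$ and for every basis vector $\e$.
\end{lemma}

\begin{proof}
Write $\e=\varphi^k\eta$, with $\eta=\e^i_{\nu/2+2}$ and $0\le k<\nu$. For $0\le t\le k$, put $j_t=0$ if $j=0$, and $j_t=h-1-k+t$ if $j=h-1$. By (3) and (1) of Lemma \ref{l:ell}, the element $\ell^1_{j_0}(\eta)$ is killed by $Y_i^{2c}Y_1^c$. By (4) and (1), if $P$ kills $\ell^t_{j_{t-1}}(\varphi^{t-1}\eta)$, then $PY_t^{2c}Y_{t+1}^c$ kills $\ell^{t+1}_{j_t}(\varphi^t\eta)$. We apply this for $t=1,\ldots,k$, and then use (1) to pass from $\ell^{k+1}_j(\e)$ to $\ell^1_j(\e)$. In the resulting monomial, each $Y_t$ has exponent at most $6c$.
\end{proof}

\section{A vanishing criterion}\label{criterion}

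Let $q$ be the smallest power of $p$ greater than $14c$. A polynomial in the coordinates which does not involve the index $0$ defines a class in $K^\ev(\cE)$, by the substitution $X_{\mu,I}\mapsto\xi_I(\mu)$. It thus defines a natural class on marked spaces.

By Lemma \ref{l:coord}, a marking of $X$ followed by $\Phi$ is a Frobenius point over $K^\ev(X)$. So $\Pi^q\ell^1_{h-1}(\e)$ vanishes on $X$, by Lemma \ref{l:chain}. Its $p$-th power vanishes already on $\cE$, by Lemma \ref{l:coord}(2). Since $K^\odd(\cE)=0$, we obtain a natural class
\begin{equation}\label{eq:zeta}
\zeta(\e)=v\,\bigl\langle\Pi^q\ell^1_{h-1}(\e)\bigr\rangle\in K^\odd(X).
\end{equation}

\begin{definition}
An \textit{admissible class} is a product of classes $\zeta(\e)$ and of classes $\Pi^qP$, where $P$ is a homogeneous polynomial in the coordinates which involves neither of the indices $0$ and $h-1$. We write $Z(X)$ for the value of an admissible class $Z$ on a marked space $X$.
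\end{definition}

\begin{proposition}\label{p:const}
Let $A$ be a non-trivial cyclic $p$-group and $D$ a space. For every marking of $X=D\times BA$ and every admissible class $Z$, the class $Z(X)$ is pulled back from $D$.
\end{proposition}

\begin{proof}
We may assume that $D$ is connected. Write $H^*(BA)=\bigwedge(e)\otimes\bF_p[w]$, where $w$ is the reduction of an integral class of degree two. Decompose the classes which define $X\to\cE$ by the K\"unneth formula. Their components of positive degree in $H^*(D)$ define a map $D\to\cE'$ to a finite product of spaces $K(\bZ/p,d)$, with $d\le3$. The marking then factors as
\[
X\stackrel{u}{\longrightarrow}T=\cE'\times BA\stackrel{\alpha_1}{\longrightarrow}\cE,
\]
and $K^\odd(T)=0$. Let $\alpha_0:T\to\cE$ be the projection to $\cE'\times\{\mathrm{point}\}$ followed by $\alpha_1$. The marking $\alpha_0u$ is pulled back from $D$. We have to show that $\alpha_0u$ and $\alpha_1u$ have the same admissible classes.

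In $S=K^\ev(T)$ consider the ideals
\[
\fj=\ker u^*,\qquad\fn=\{s: s^p=0\},\qquad\fj_0=\{s\in\fj\cap\fn:\langle s\rangle=0\}.
\]
By Lemma \ref{l:func}, $\fj_0$ is indeed an ideal and it contains $\fj\fn$. So we can form the ring
\[
R=S/\fj\ \oplus\ \fn/\fj_0,
\]
in which the second summand has square zero. For $x\in H^*(T)$, let $\Phi^\flat(x)$ be obtained from $\Phi(x)$ by reading $\xi_I(x)$ in the second summand if $h-1\in I$, and in the first one otherwise. As $\theta_{h-1}^2=0$, this is again a ring homomorphism. It kills $w$. By Lemma \ref{l:func}(3), it also kills every class which vanishes on $X$.

For $x\in\cF$, write $\alpha_1^*x\equiv x_0+ex_1$ modulo $w$, with $x_0,x_1\in H^*(\cE')$, and set
\[
\Psi_0(x)=\Phi^\flat(x_0)+\theta_0\Phi^\flat(x_1),\qquad
\Psi_1(x)=\Phi^\flat(x_0+ex_1)+\theta_0\Phi^\flat(x_1).
\]
These maps are multiplicative, since they are obtained by substituting $\theta_0$, respectively $\theta_0+\Phi^\flat(e)$, for $e$. If $x\in\fr$, then $x_0$ and $x_1$ vanish on $D$. Hence $\Psi_0$ and $\Psi_1$ are points over $R$. The part of $\Psi_t$ without $\theta_0$ is $\Phi^\flat\alpha_t^*$. The two points have the same coordinates $X_{\mu,I}$ for $0\in I$. Let $\fp\subset R$ be the ideal generated by these. All the other coordinates of $\Psi_0$ and $\Psi_1$ agree modulo $\fp$.

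The same formulas, with $\Phi$ modulo $\fj$ in place of $\Phi^\flat$, define Frobenius points over $S/\fj$, by Lemma \ref{l:coord}(2). The polynomial $\Pi^{6c}\ell^1_0(\e)$ vanishes at these by Lemma \ref{l:chain}. As it does not involve the index $h-1$, it also vanishes at $\Psi_0$ and $\Psi_1$. Let $\Pi_t\in R$ be the value of $\Pi$ at $\Psi_t$. Lemma \ref{l:ell}(2) gives
\[
\Pi_0^{7c}\,\fp=\Pi_1^{7c}\,\fp=0.
\]
Since $\Pi_1-\Pi_0\in\fp$, we get $(\Pi_1-\Pi_0)^{14c+1}=0$, and therefore $\Pi_1^q=\Pi_0^q$. This element kills $\fp$. So for every polynomial $P$, the polynomial $\Pi^qP$ takes the same value at $\Psi_0$ and at $\Psi_1$.

If $P$ involves neither $0$ nor $h-1$, this says that $(\alpha_1^*-\alpha_0^*)(\Pi^qP)$ lies in $\fj$. If $P=\ell^1_{h-1}(\e)$, it says that this difference lies in $\fj_0$, so the two classes \eqref{eq:zeta} agree.
\end{proof}

\begin{theorem}\label{t:crit}
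Let $N$ be a marked manifold of dimension $m<2p^h-2$, and let $g$ be a diffeomorphism of $N$ of order $p$. If the marking extends to the mapping torus of $g$, then $Z(N)=0$ for every admissible class $Z$ of degree $m$.
\end{theorem}

\begin{proof}
\textit{Step 1.} Let $N_j$ be the Borel construction for the action of $\bZ/p^j$ on $N$ generated by $g$. The mapping torus $N_\infty$ is the Borel construction for $\bZ$, and there are maps $N\to N_\infty\to N_{j+1}\to N_j$. For a finite $\bF_p[\bZ/p]$-module $L$, inflation gives $\varinjlim H^*(\bZ/p^j;L)=H^*(\bZ;L)$. Comparing spectral sequences, we find $\varinjlim H^*(N_j)=H^*(N_\infty)$. A marking is given by finitely many classes subject to finitely many relations. So our marking extends to $N_j$ for some $j\ge2$. Put $z=Z(N_j)$.

\smallskip
\noindent
\textit{Step 2.} We show that $z$ comes from $N_1$. The fibre of $N_j\to N_1$ is $BA$, where $A=p\bZ/p^j$. Let $y\in K^2(N_j)$ be the Euler class of a faithful character of $\bZ/p^j$. By the Leray--Hirsch theorem, $K^*(N_j)$ is free over $K^*(N_1)$ on the powers $y^i$ with $i<|A|^h$. Write $z=\sum z_iy^i$.

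As $A$ acts trivially on $N$, the addition $\bZ/p^j\times A\to\bZ/p^j$ induces a map $\rho:N_j\times BA\to N_j$ over $N_1$. Thus $\rho^*z=\sum z_i(\rho^*y)^i$. By Leray--Hirsch again, the $(\rho^*y)^i$ form a basis of $K^*(N_j\times BA)$ over $K^*(N_j)$, acting through the projection. By Proposition \ref{p:const}, $\rho^*z$ is a multiple of the basis element $1$. Hence $z_i=0$ for $i>0$, and $z$ is the pull-back of $z_0$.

\smallskip
\noindent
\textit{Step 3.} We show that $z_0$ comes from the orbit space $N/g$. Let $F$ be the fixed set of $g$. Since the action is free outside $F$, the space $N/g$ is the homotopy pushout of
\[
N_1\longleftarrow F\times B\bZ/p\longrightarrow F.
\]
By Proposition \ref{p:const}, the restriction of $z$ to $F\times B\bZ/p^j$ is pulled back from $F$. The map $K^*(F\times B\bZ/p)\to K^*(F\times B\bZ/p^j)$ is injective, as in Step 2. So the restriction of $z_0$ to $F\times B\bZ/p$ is pulled back from $F$, and the Mayer--Vietoris sequence gives the claim.

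It follows that $Z(N)$ lies in the image of $K^m(N/g)$. An equivariant triangulation makes $N/g$ a complex of dimension $m$, so \eqref{eq:low} applies to it. The map $g$ preserves the orientation, because $p$ is odd, and it permutes the $m$-simplices freely. Hence the fundamental class of $N$ maps to zero in $H_m(N/g;\bF_p)$, and $Z(N)=0$.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{proof}

We need a simply connected marked $m$-manifold with a non-zero admissible class of degree $m$. We first find one which is not simply connected.

\subsection{A finite $p$-group.}
Let $W$ be the dual of $W^*$, and let $b:V\times V\to W$ be the alternating map dual to the inclusion $W^*\subset\bigwedge^2V^*$. Let $G$ be the set $V\times W$ with the product
\[
(t,w)(t',w')=(t+t',\,w+w'+b(t,t')).
\]
The cocycle $b$ becomes a coboundary on $G$. As $p$ is odd, this means that $W^*\subset H^2(BV)$ maps to zero in $H^2(BG)$. Hence $BG^r$ is marked. Let $y_\sigma\in H^2(BV)\otimes\bF$ be the Bockstein of $\e_\sigma$. These classes generate a polynomial ring.

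\begin{lemma}\label{l:infl}
Suppose that $\nu\ge100d$, where $d\ge1$. A non-zero polynomial in the $y_\sigma$ with $|\sigma|\le d$, of cohomological degree at most $d$, has non-zero image in $H^*(BG)\otimes\bF$.
\end{lemma}

\begin{proof}
The group $\bF^\times$ acts on $V$ by multiplication and preserves $W^*$, so it acts on $G$. The spectral sequence of the central extension $W\to G\to V$, tensored with $\bF$, splits according to weights in $\bZ/(p^\nu-1)$. Its second page is $H^*(BV)\otimes H^*(BW)\otimes\bF$. The generators $\e_\sigma,y_\sigma$ have weight $p^\sigma$. The generators coming from $W$ have weights $p^\sigma+p^\tau$, with $\tau-\sigma\in\{\nu/2,\nu/2+1\}$.

A non-empty sum of at most $2d$ powers of $p$ is brought to its reduced form, with all digits less than $p$, by at most $2d$ carries. Each carry moves terms by one position in $\bZ/\nu$, and the reduced form is determined by the weight. For a non-constant monomial as in the statement, all non-zero digits therefore lie within distance $3d$ of the position $0$.

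Consider now a monomial of degree at most $d$ which involves a generator coming from $W$. One of its positions $\sigma,\tau$ has distance at least $24d$ from $0$. So its weight has a non-zero digit at distance at least $22d$ from $0$. The two kinds of monomials thus have different weights, and no differential can hit a weight component of our polynomial.
\end{proof}

\subsection{Representation by manifolds.}
We use the Milnor operations $Q_j$. They are derivations, and on $BV$ they satisfy $Q_j\e_\sigma=y_{\sigma-j}^{p^j}$ and $Q_jy_\sigma=0$.

\begin{lemma}\label{l:repr}
Let $x\in H^m(X_1\times\cdots\times X_r)\otimes\bF$. Suppose that $Q_{n-1}\cdots Q_0\,x$ is the cross product of non-zero classes $x_i\in H^*(X_i)\otimes\bF$ of degrees less than $2p^n-2$. Then there is a map from an $m$-manifold to $X_1\times\cdots\times X_r$ under which $x$ has non-zero pull-back.
\end{lemma}

\begin{proof}
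We use the spectra $P(j)=BP/(p,v_1,\ldots,v_{j-1})$, with $P(0)=BP$, see \cite{JW, Wu}. They are ring spectra and fit into cofibre sequences
\[
P(j)\longrightarrow P(j+1)\stackrel{\partial}{\longrightarrow}\Sigma^{2p^j-1}P(j).
\]
The cohomology of $P(j)$ is generated over the Steenrod algebra by a class $U_j$ of degree zero, subject to the relations $Q_iU_j=0$ for $i\ge j$. Hence $\partial^*U_j$ is a non-zero multiple of $Q_jU_{j+1}$. The class $U_j$ allows us to evaluate cohomology classes on $P(j)_*(X)$. Since $Q_j(U_{j+1}\times x')$ vanishes on spheres, we have
\begin{equation}\label{eq:Q}
x'(\partial\kappa)=(\text{non-zero scalar})\cdot(Q_jx')(\kappa)\qquad\text{for }\kappa\in P(j+1)_*(X).
\end{equation}

The map $P(n)_*(X_i)\to H_*(X_i;\bF_p)$ is onto in degrees less than $2p^n-2$. So each $x_i$ is non-zero on a class in $P(n)_*(X_i)$. Let $\kappa$ be the cross product of these classes. By \eqref{eq:Q}, $x$ is non-zero on the $BP$-homology class $\partial^n\kappa$. As $BP$ is a summand of $MU_{(p)}$, the class $x$ is non-zero on a closed stably complex manifold, and hence on one of its components.
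\end{proof}

\subsection{End of the proof.}
\textit{Step 1.} For $1\le n\le\nu$ and $0\le a,a'\le r$, consider the admissible class
\[
Z=\Bigl(\Pi^q\prod_{i\le a}Y_i\prod_{i\le a'}\ell^i_1(\e^i_1)\Bigr)\ \zeta(\e^1_{-1})\,\zeta(\e^1_0)\cdots\zeta(\e^1_{n-2}).
\]
Let $\delta_0=2(p+\cdots+p^{12})$ be the degree of $Y_i$. The degree of $Z$ is
\begin{equation}\label{eq:deg}
m=n+2pa'+\delta_0\bigl((np+1)qr+npc_0+a+a'c_0\bigr).
\end{equation}
It does not depend on $h$, and we take $h>\nu$ so large that $2p^{h-1}>m+1$.

Let $X$ be a complex of dimension $m$, marked through a map to $BG^r$. The map $X\to\cE$ factors through $T=BV^r$, and $K^\odd(T)=0$. On $T$ the coordinates are the minors of the matrix $(\xi_j(\e))$, so that $\ell^i_j(\e)=Y_i^{c_0}\xi_j(\e)$. By Lemma \ref{l:func}(1) and (4), on $X$ we have
\[
\zeta(\e)=\gamma\,\Pi^{pq}\,Y_1^{pc_0}\,\varphi\e.
\]
Under \eqref{eq:low}, the class $Y_i$ becomes $\Delta=\det(y_{\sigma-j}^{p^j})_{1\le\sigma,j\le12}$, taken on the $i$-th factor, and $\xi_1(\e^i_1)$ becomes $y_0^p$. Thus $Z(X)$ is a non-zero multiple of the pull-back of
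\[
x=(F_1\,\e_0\cdots\e_{n-1})\times F_2\times\cdots\times F_r\ \in H^m(BG^r)\otimes\bF.
\]
Here each $F_i$ is a monomial in $\Delta$ and $y_0$ of cohomological degree at most $Cn$, where $C$ depends only on $p$. Moreover,
\begin{equation}\label{eq:Qx}
Q_{n-1}\cdots Q_0\,x=\pm(F_1\Delta')\times F_2\times\cdots\times F_r,\qquad
\Delta'=\det(y_{\sigma-j}^{p^j})_{0\le\sigma,j<n}.
\end{equation}
The polynomials $\Delta$ and $\Delta'$ are non-zero, since in each of them the diagonal term is the only power of $y_0$. The degree of $\Delta'$ is $2(p^n-1)/(p-1)<p^n$.

\smallskip
\noindent
\textit{Step 2.} We now choose the parameters. Fix $n_0\ge12$ such that $Cn<p^n-2$ for all $n\ge n_0$. Put $d=2p^{n_0+2p}$ and $\nu=100d$. These numbers depend only on $p$.

Let $m$ be given. Since $2p$ divides $\delta_0$, we can choose $n$ with $n_0\le n<n_0+2p$, and then $a'$ with $0\le a'<\delta_0/2p$, so that $\delta_0$ divides $m-n-2pa'$. Division with remainder gives $r$ and $a$, with $0\le a<(np+1)q$, which satisfy \eqref{eq:deg}. If $m$ is large, then $r$ exceeds $\nu$, $a$ and $a'$. Finally we choose $h$ as in Step 1.

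The factors in \eqref{eq:Qx} have degrees less than $2p^n-2$, and they are non-zero in $H^*(BG)\otimes\bF$ by Lemma \ref{l:infl}. Lemma \ref{l:repr} now gives a marked $m$-manifold $M_0$ with $Z(M_0)\ne0$.

\smallskip
\noindent
\textit{Step 3.} Choose homogeneous generators of $\fr$, those of degree two being linearly independent. They define a map from $\cE$ to a product of Eilenberg--Mac Lane spaces, which is onto on $\pi_2$. Its homotopy fibre $B$ is therefore simply connected. The space $B$ is marked, and the marking of $M_0$ is induced by a map $M_0\to B$.

Kill $\pi_1(M_0)$ by surgeries on circles, and call the result $M$. Since $B$ is simply connected, the map to $B$ extends over the trace of the surgeries. The trace is thus a marked oriented cobordism. Applying \eqref{eq:low} to it, we see that $Z(M)$ and $Z(M_0)$ take the same value on the fundamental classes. So $Z(M)\neq0$.

Let now $f:N\to M$ and $g$ be as in the theorem, and mark $N$ by means of $f$. A homotopy from $f$ to $f\circ g$ extends $f$, and hence the marking, to the mapping torus of $g$. By Theorem \ref{t:crit} we have $f^*Z(M)=Z(N)=0$. Therefore $p$ divides $\deg f$, which proves Theorem \ref{t:main}. \qed

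\section{Homologically trivial actions}\label{homol}

The hypothesis of Theorem \ref{t:crit} is cohomological. This gives information on periodic maps which are not assumed to be homotopic to the identity.

\begin{proposition}\label{p:homol}
Let $M$ be the manifold constructed in Section \ref{proof}, and let $f:N\to M$ have degree prime to $p$. Then no diffeomorphism of $N$ of order $p^2$ acts trivially on $H^*(N)$.
\end{proposition}

\begin{proof}
Let $g$ be such a diffeomorphism and $T_g$ its mapping torus. By the Wang sequence, $H^*(T_g)\to H^*(N)$ is onto. Its kernel is the ideal generated by the class $t\in H^1(T_g)$ pulled back from the circle. Hence the marking $N\to\cE$ induced by $f$ extends to a map $T_g\to\cE$, and this map sends $\fr$ into the ideal $(t)$. The class $t$ vanishes on the $p$-fold cover $T_{g^p}$ of $T_g$. So the marking extends to $T_{g^p}$. Theorem \ref{t:crit}, applied to $g^p$, gives $f^*Z(M)=0$, a contradiction.
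\end{proof}

\begin{remark}
In large dimensions one may take the connected sum of the manifolds attached to finitely many odd primes. Every map to it from a manifold with a non-trivial circle action has degree divisible by all of these primes.
\end{remark}

\begin{remark}
Our results have the following limits. They say nothing about involutions or about finite groups which act non-trivially on cohomology, so they answer the question of Raymond and Schultz only for connected groups. The dimensions are very large and we have not tried to estimate them.

One would also like to replace circle actions by the local torus actions known as $F$-structures. Paternain and Petean \cite{PP} raised the possibility that every simply connected manifold of dimension at least five has an $F$-structure. We do not decide this. Theorem \ref{t:main} excludes a single global action, even on a dominating manifold, but the proof of Theorem \ref{t:crit} does not cover the overlap of several local actions.
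\end{remark}

\end{document}
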